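# Weak simulation of quantum protocols at their information cost

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that every two-party quantum protocol with classical inputs and quantum information cost $I$ can be simulated without communication by players who share entanglement and may abort. Both players continue with probability $2^{-O(I+1)}$, nearly independently of the inputs, and their outputs then have nearly the correct distribution. The bound holds for every input distribution. It does not depend on the number of rounds, the communication, or the lengths of the inputs and outputs.

It follows that $2^{O(I+1)}$ bits and shared entanglement suffice for any relation or sampling task of quantum information complexity $I$. Such a bound was known for Boolean functions and for product distributions. We also prove a strong direct product theorem for two-party quantum communication in terms of the quantum efficiency bound, removing the product-distribution assumption of Jain and Kundu.

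The proofs rest on a non-commutative version of the sampling procedure of Braverman and Weinstein.

## 1 Introduction

This paper asks whether the information revealed by a quantum protocol, by itself, limits the communication needed for its task. Alice and Bob receive inputs $(x,y)\sim\mu$, share entanglement, exchange qubits, and output $a$ and $b$. Touchette [Tou15] defined the quantum information cost of such a protocol, and showed that quantum information complexity equals amortized quantum communication. Our question is therefore a direct sum question: if many copies of a task cost $I$ qubits each, what can a single copy cost?

For classical protocols the answer is $2^{O(I+1)}$ bits [Bra12]. Braverman and Weinstein [BW12] explained this through a *weak simulation*, which reproduces the protocol with probability about $2^{-O(I)}$ and otherwise reports failure. Kerenidis et al. [KLLRX12] turned their procedure into a zero-communication protocol, and deduced that the relaxed partition bound is a lower bound on information complexity.

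The quantum picture has been incomplete. An exponential bound is known for Boolean functions [BGKMT15], but its proof goes through generalized discrepancy, so it gives no simulation and does not cover relations. The known simulations either assume that $\mu$ is a product distribution [JRS05] or pay for the number of rounds [Tou15]. The same product assumption appears in the direct product theorem of Jain and Kundu [JK21]. To our knowledge, both problems have remained open for general distributions.

### 1.1 Our results

In an *abortable strategy*, the players share entanglement and randomness and do not communicate. Each player either produces an output or aborts. We write $q(a,b|x,y)$ for the probability that neither aborts and the outputs are $a,b$. The output distribution of a protocol $\Pi$ is denoted $p_\Pi(a,b|x,y)$. For an array $g$ of this form, put
$$\|g\|_\mu=\sum_{x,y}\mu(x,y)\sum_{a,b}|g(a,b|x,y)|.$$

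**Theorem 1.** *For every quantum protocol $\Pi$, every distribution $\mu$ and every $\delta\in(0,1)$, there are an abortable strategy $q$ and a number $\eta>0$ such that*
$$\|q/\eta-p_\Pi\|_\mu\le\delta
\qquad\text{and}\qquad
\log(1/\eta)=O\!\left(\frac{\mathsf{QIC}_\mu(\Pi)+1}{\delta^4}\right).$$

Repeating the strategy gives a compression theorem.

**Corollary 1.** *There is a protocol $\Pi'$ that uses shared entanglement and two classical messages, of total length $2^{O((\mathsf{QIC}_\mu(\Pi)+1)/\delta^4)}$, such that $\|p_{\Pi'}-p_\Pi\|_\mu\le\delta$.*

An exponential loss is unavoidable, since quantum information and quantum communication can be exponentially far apart [ATYY17].

**Remark 1.** If $\mathsf{QIC}_\mu(\Pi)$ is replaced by $\max_\mu\mathsf{QIC}_\mu(\Pi)$, then Theorem 1 and Corollary 1 hold with error at most $\delta$ on every input.

Theorem 1 also gives a lower bound technique. Let $F\subseteq\mathcal X\times\mathcal Y\times\mathcal A\times\mathcal B$ be a relation. For an abortable strategy, let $s(x,y)$ be the probability that neither player aborts. Let $e(x,y)$ be the probability that neither aborts and the outputs violate $F$. Define the *relaxed quantum efficiency*
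$$\mathsf{eff}^*_\varepsilon(F,\mu)=\inf\left\{\frac1\eta:\ \text{some abortable strategy has }\ \mathbb E_\mu\!\left[\left|\frac s\eta-1\right|+\frac e\eta\right]\le\varepsilon\right\}.$$
This is a distributional version of the quantum efficiency (or partition) bound of Laplante, Lerays and Roland [LLR12]. It is relaxed in that $s$ need only be close to $\eta$.

**Corollary 2.** *Every protocol $\Pi$ that solves $F$ with error at most $\varepsilon$ under $\mu$ satisfies*
$$\mathsf{QIC}_\mu(\Pi)+1\ge\Omega\!\left(\delta^4\log\mathsf{eff}^*_{\varepsilon+\delta}(F,\mu)\right).$$

Our second theorem concerns $n$ independent instances.

**Theorem 2.** *There is an absolute constant $c_0$ with the following property. Let $F$ be any relation, $\mu$ any distribution, and $\varepsilon,\delta\in(0,1/2]$. Suppose that*
$$\log\mathsf{eff}^*_{\varepsilon+\delta}(F,\mu)>c_0\,\delta^{-4}(1+C/n).$$
*Then every entanglement-assisted protocol with $C$ qubits of communication, and any number of rounds, solves all $n$ instances drawn from $\mu^n$ with probability at most*
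$$(1-\varepsilon)^{\lfloor \delta^2n/(100\log(2|\mathcal A||\mathcal B|))\rfloor}.$$

The starting point for both theorems is the idea of [BW12]. The probability of a classical transcript is a product of two factors. Each player knows one factor and has an estimate of the other. When the information cost is $I$, inflating the estimates by $2^{O(I)}$ makes them dominate the true factors. Each player can then filter a public sample alone, and the samples that survive both filters have the right distribution.

In the quantum setting the factors are matrices that need not commute. We prove a form of domination that remains valid for matrices (Proposition 1), and show that the two filters can still be combined (Propositions 2 and 3).

### 1.2 Comparison and connections to prior results

The closest results are those of Braverman, Garg, Ko, Mao and Touchette [BGKMT15] and of Jain and Kundu [JK21].

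The first paper combines amortization with Sherstov's direct product theorem [She12] to show that generalized discrepancy is a lower bound on quantum information complexity. Its exponential bound for Boolean functions follows from this. We also pass through amortization, but we extract a simulation from the many-copy protocol. This is why our bound covers arbitrary outputs.

Jain and Kundu prove a direct product theorem in terms of an average-case quantum efficiency, for product distributions. A strategy meeting our definition has average non-abort probability $(1\pm\varepsilon)\eta$ and conditional error at most $\varepsilon/(1-\varepsilon)$. Up to these changes of parameters, our quantity is thus at least as large as the average-case one. Their work also treats more than two players and the regime of very small communication, which ours does not.

We use several existing ideas.

- The two-sided filtering, and the random test that both players chose the same sample, come from [BW12, KLLRX12].
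- Fixing Alice's inputs on one side of a coordinate and Bob's on the other is from [BBCR10]. The conditioning argument for Theorem 2 is from [Raz98, Hol09].
- Sorting singular values into randomly shifted windows comes from the quantum correlated sampling of Dinur, Steurer and Vidick [DSV15].
- We purify a matrix through its resolvents, and telescope the matrix function $s\ln s$ along the coordinates. We recall both devices from the proof of exponential parallel repetition for entangled games [Ope26], and they should be credited to that work. We prove the forms we need.

In the last two settings the information per coordinate is close to zero, so the players' estimates of the target state are close to it. Here the information is large, and the estimates can be almost orthogonal to the target. The sampling lemma for this regime (Lemma 3) is our main technical contribution.

## 2 Preliminaries

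**Notation.** All input and output sets are finite, and inputs of marginal probability zero are discarded. We write $\|\cdot\|$ for the Hilbert–Schmidt norm and $\preceq$ for the positive semidefinite order. A *contraction* has operator norm at most $1$. Logarithms are binary unless written $\ln$. Throughout,
$$\varphi(s)=s\ln s\quad(\varphi(0)=0),\qquad e_t(s)=\frac{s^2}{s+t}.$$

### 2.1 States and measurements

We identify a bipartite vector with a matrix $Z$. A *partial measurement* is a family of positive operators whose sum is at most the identity. Suppose Alice applies a partial measurement $(M^a)$ and Bob applies the transposes of a partial measurement $(N^b)$. The outcome $(a,b)$ then has weight $\operatorname{tr}(M^aZN^bZ^\dagger)$.

The maps $Z\mapsto M^aZN^b$ are positive operators on Hilbert–Schmidt space, with sum at most the identity. Cauchy–Schwarz therefore gives
$$\sum_{a,b}\left|\operatorname{tr}(M^aZN^bZ^\dagger)-\operatorname{tr}(M^aZ'N^bZ'^\dagger)\right|\le\|Z-Z'\|\,(\|Z\|+\|Z'\|).\tag{1}$$

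### 2.2 Communication complexity

We use the standard model with finite-dimensional shared entanglement and message lengths fixed in advance.

**Lemma 1.** *For a protocol with $C$ qubits of communication, there are a square matrix $D_0$ with $\|D_0\|=1$, a set of $2^{2C}$ transcripts $m$, and partial measurements $(E_x^{m,a})_a$ and $(E'^{\,m,b}_y)_b$ such that*
$$\Pr[m,a,b\mid x,y]=\operatorname{tr}\!\left(E_x^{m,a}D_0E'^{\,m,b}_yD_0^\dagger\right).$$

*Proof.* Teleport each message, obtaining a protocol with $2C$ classical bits and shared state $D_0$. Once $m$ is fixed, each player's successive operations compose to a trace non-increasing instrument on that player's own registers. Take the effects of these instruments, transposed in Bob's case. ∎

Guessing $m$ with shared randomness shows that $\log\mathsf{eff}^*_\varepsilon(F,\mu)\le2C$ whenever a $C$-qubit protocol has error at most $\varepsilon$.

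### 2.3 The information cost of a quantum protocol

Purify the input as $\sum_{x,y}\sqrt{\mu(x,y)}\,|x\rangle|y\rangle|x,y\rangle_{\mathsf R}$, and implement all operations as isometries. Let $\mathsf M_t$ be the $t$-th message, and let $\mathsf H_t$ be the registers held by its receiver when it is sent. Then
$$\mathsf{QIC}_\mu(\Pi)=\frac12\sum_t I(\mathsf M_t;\mathsf R\mid\mathsf H_t).$$
The only property of this quantity that we use is Touchette's amortization theorem, which is proved by applying quantum state redistribution to each message.

**Lemma 2 ([Tou15]).** *For every $\Pi$, $\mu$ and $\gamma>0$, and all sufficiently large $n$, there is a protocol with at most $n(\mathsf{QIC}_\mu(\Pi)+\gamma)$ qubits of communication with the following property. On inputs from $\mu^n$, the joint distribution of its inputs and outputs is within $\ell_1$ distance $\gamma$ of that of $n$ independent runs of $\Pi$.*

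## 3 Proof of Theorem 1

Both theorems follow from the next statement, which extracts a weak simulation of one coordinate from a protocol for many.

**Theorem 3.** *Consider a $C$-qubit protocol on inputs $(X_i,Y_i)_{i\le n}\sim\mu^n$, with outputs $(A_i,B_i)_{i\le n}$. Let $S\subset[n]$ have size $k<n$, and let $W$ be an event of probability $\omega>0$ determined by $(X_S,Y_S,A_S,B_S)$. Choose $i\notin S$ uniformly, and write the law of $(X_i,Y_i,A_i,B_i)$ given $W$ as $\mu(x,y)w(a,b|x,y)$. Put*
$$\zeta=\sqrt{\frac{2\ln(1/\omega)}{n-k}}.$$
*Then $\mathbb E_\mu\big|\sum_{a,b}w-1\big|\le\zeta$. Moreover, for every $\delta\in(0,1)$ there are an abortable strategy $q$ and $\eta>0$ with $\|q/\eta-w\|_\mu\le\delta+\zeta$ and*
$$\log(1/\eta)=O\!\left(\delta^{-4}\left(1+\frac{C+k\log(|\mathcal A||\mathcal B|)+\log(1/\omega)}{n-k}\right)\right).$$

We first deduce Theorem 1. The corollaries and Theorem 2 are deduced in Appendices B and C.

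**Proof of Theorem 1.** Take the protocol of Lemma 2 with $\gamma=\delta/2$. Apply Theorem 3 with $S=\emptyset$, the sure event $W$, and accuracy $\delta/2$. Then $\zeta=0$ and $C/n\le\mathsf{QIC}_\mu(\Pi)+1$. Passing to a random coordinate does not increase $\ell_1$ distance, so $\|w-p_\Pi\|_\mu\le\delta/2$. The triangle inequality completes the proof. ∎

The proof of Theorem 3 goes through a sampling lemma, for which we need a definition.

**Definition 1.** A *system* over $\mu$ consists of a $d\times d$ matrix $D$ and positive semidefinite $d\times d$ matrices $P_x^a,Q_y^b$. Its weights are
$$w(a,b|x,y)=\operatorname{tr}(P_x^aDQ_y^bD^\dagger),$$
and we require $\mathbb E_\mu\sum_{a,b}w=1$. Put
$$P_x=\sum_aP_x^a,\qquad Q_y=\sum_bQ_y^b,\qquad \bar P_y=\mathbb E[P_X\mid Y=y],\qquad\bar Q_x=\mathbb E[Q_Y\mid X=x].$$
The *information* of the system is $\mathcal I=\mathcal I_A+\mathcal I_B$, where
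$$\mathcal I_A=\mathbb E\operatorname{tr}\!\big[(\varphi(P_X)-\varphi(\bar P_Y))\,DQ_YD^\dagger\big],\qquad
\mathcal I_B=\mathbb E\operatorname{tr}\!\big[(\varphi(Q_Y)-\varphi(\bar Q_X))\,D^\dagger P_XD\big].$$

For a classical protocol, take $D$ to be the identity, and let the diagonals of $P_x$ and $Q_y$ list the two factors of each transcript's probability. Then $\bar P_y$ and $\bar Q_x$ are the estimates used in [BW12], and $\mathcal I$ is the internal information cost in nats.

**Lemma 3 (sampling lemma).** *For every system and every $\delta\in(0,1)$, there are an abortable strategy $q$ and $\eta>0$ such that $\log(1/\eta)=O((\mathcal I+1)/\delta^4)$ and*
$$\|q/\eta-w\|_\mu\le\delta+\mathbb E_\mu\Big|\sum_{a,b}w-1\Big|.$$

We need the following matrix inequality, proved in Appendix A.

**Claim 1.** *Let $P$ be a random positive semidefinite matrix with finitely many values. Put $\bar P=\mathbb EP$ and $\rho_t=t(\bar P+t)^{-1}$. Then $\mathbb E\varphi(P)\succeq\varphi(\bar P)$, and*
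$$\int_0^\infty\mathbb E\big[\rho_t\,e_t(P)\,\rho_t\big]\frac{dt}t\ \preceq\ 2\big(\mathbb E\varphi(P)-\varphi(\bar P)\big)+2\bar P.$$

In particular $\mathcal I_A,\mathcal I_B\ge0$.

**Proof of Lemma 3.** Set
$$\epsilon=\delta/13,\qquad\kappa=6(\mathcal I+2)/\epsilon^2,\qquad K=e^\kappa,\qquad\mathcal H=\ell^2(\mathbb Z)\otimes\mathbb C^d.$$
The space $\mathcal H$ is used only in the analysis. The final strategy is finite-dimensional.

We begin by constructing a target state $\Psi_{xy}$, an estimate $U_x$ known to Alice, and an estimate $V_y$ known to Bob. Each estimate becomes close to the target when the other player applies a contraction.

**Proposition 1.** *There are finite-rank operators $\Psi_{xy},U_x,V_y$, contractions $\Theta_x,\Theta'_y$, and partial measurements $(M_x^a),(N_y^b)$ on $\mathcal H$ such that*
$$w(a,b|x,y)=\operatorname{tr}(M_x^a\Psi_{xy}N_y^b\Psi_{xy}^\dagger),\qquad\|\Psi_{xy}\|^2=\sum_{a,b}w(a,b|x,y),$$
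$$\mathbb E_\mu\big[\|\Psi_{xy}-U_x\Theta'_y\|^2+\|\Psi_{xy}-\Theta_xV_y\|^2\big]\le\epsilon^2,\tag{2}$$
$$\mathbb E_\mu\big[\|U_x\|^2+\|V_y\|^2\big]\le K.\tag{3}$$

*Proof.* Draw $u$ uniformly from $[0,1)$, and let $t_\ell=e^{\kappa(\ell+u)}$ for $\ell\in\mathbb Z$. For every nonnegative function $g$,
$$\mathbb E_u\sum_\ell g(t_\ell)=\frac1\kappa\int_0^\infty g(t)\frac{dt}t.\tag{4}$$

Let $f_\ell=e_{t_\ell}-e_{t_{\ell+1}}$. For $s\ge0$ we have
$$\sum_\ell f_\ell(s)=s,\qquad0\le f_\ell(s)\le e_{t_\ell}(s),\qquad f_\ell(s)\le s-e_{t_{\ell+1}}(s)\le t_{\ell+1}.$$

For a positive semidefinite matrix $H$, define $\Gamma(H),\Lambda(H):\mathbb C^d\to\mathcal H$ and $\Theta(H):\mathcal H\to\mathcal H$ by
$$\Gamma(H)=\sum_\ell|\ell\rangle\otimes f_\ell(H)^{1/2},\qquad
\Lambda(H)=\sum_\ell|\ell\rangle\otimes t_{\ell+1}^{1/2}\,H(H+t_\ell)^{-1},$$
$$\Theta(H)=\sum_\ell|\ell\rangle\langle\ell|\otimes\big(f_\ell(H)/t_{\ell+1}\big)^{1/2}.$$
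Then $\Gamma(H)^\dagger\Gamma(H)=H$, and $\Theta(H)$ is a self-adjoint contraction. The series
$$\Lambda(H)^\dagger\Lambda(H)=K\sum_\ell t_\ell H^2(H+t_\ell)^{-2}$$
converges. By (4), its expectation over $u$ is $(K/\kappa)H$.

Now set
$$\Psi_{xy}=\Gamma(P_x)D\,\Gamma(Q_y)^\dagger,\qquad U_x=\Gamma(P_x)D\,\Lambda(\bar Q_x)^\dagger,\qquad V_y=\Lambda(\bar P_y)D\,\Gamma(Q_y)^\dagger,$$
together with $\Theta_x=\Theta(P_x)$ and $\Theta'_y=\Theta(Q_y)$. Using pseudo-inverses, let
$$M_x^a=\Gamma(P_x)P_x^{-1}P_x^aP_x^{-1}\Gamma(P_x)^\dagger.$$
These operators sum to a projection and satisfy $\Gamma(P_x)^\dagger M_x^a\Gamma(P_x)=P_x^a$. Define $N_y^b$ in the same way from $Q_y^b$. The two identities involving $w$ follow.

Fix $y$, and let $\rho_t=t(\bar P_y+t)^{-1}$. Then
$$\Gamma(P_x)-\Theta(P_x)\Lambda(\bar P_y)=\sum_\ell|\ell\rangle\otimes f_\ell(P_x)^{1/2}\rho_{t_\ell}.$$
Since $f_\ell\le e_{t_\ell}$,
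$$\|\Psi_{xy}-\Theta_xV_y\|^2\le\sum_\ell\operatorname{tr}\!\big[\rho_{t_\ell}e_{t_\ell}(P_x)\rho_{t_\ell}\,DQ_yD^\dagger\big].$$
Average over $u$, and over $x$ given $y$, using (4) and Claim 1. Then average over $y$, using $\mathbb E\operatorname{tr}(\bar P_YDQ_YD^\dagger)=1$. The result is at most $(2\mathcal I_A+2)/\kappa$.

Symmetrically, the mean of $\|\Psi_{xy}-U_x\Theta'_y\|^2$ is at most $(2\mathcal I_B+2)/\kappa$. Thus the left side of (2) has expectation at most $\epsilon^2/3$ over $u$. The left side of (3) has expectation $2K/\kappa\le K/3$. By Markov's inequality, some $u$ satisfies both (2) and (3). ∎

Next we show that the two estimates assign roughly the same scale to most of the target. Put
$$\theta=\epsilon/\sqrt K,\qquad\lambda=\epsilon^{-2}\ln(1/\theta).$$
For a shift $v\in[0,1)$, let $s_h=e^{\lambda(h+v)}$, and call $(s_{h-1},s_h]$ the $h$-th *window*. Let $L_{x,h}$ project onto the left singular vectors of $U_x$ with singular value in this window. Let $R_{y,h}$ project onto the right singular vectors of $V_y$ with singular value in this window. Define
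$$\widetilde\Psi_{xy}=\sum_hL_{x,h}\,U_x\Theta'_y\,R_{y,h}.$$

**Proposition 2.** *For some $v$, we have $\mathbb E_\mu\|\widetilde\Psi_{xy}-\Psi_{xy}\|^2\le6\epsilon^2$.*

*Proof.* Fix $x,y$ and omit them from the notation. Choose an orthonormal eigenbasis $(\alpha_i)$ of $UU^\dagger$, with eigenvalues $\sigma_i^2$. Choose an orthonormal eigenbasis $(\beta_j)$ of $V^\dagger V$, with eigenvalues $\tau_j^2$. For any operator $Z$, write $Z_{ij}=\langle\alpha_i,Z\beta_j\rangle$.

The vectors $\alpha'_i=U^\dagger\alpha_i/\sigma_i$ with $\sigma_i>0$ are orthonormal. Since $\Theta'$ is a contraction, Bessel's inequality gives
$$\sum_{\sigma_i\le\theta\tau_j}|(U\Theta')_{ij}|^2
\le\theta^2\sum_j\tau_j^2\sum_{i:\sigma_i>0}|\langle\alpha'_i,\Theta'\beta_j\rangle|^2
\le\theta^2\|V\|^2.$$
Symmetrically,
$$\sum_{\tau_j\le\theta\sigma_i}|(\Theta V)_{ij}|^2\le\theta^2\|U\|^2.$$

Call a pair $(i,j)$ *far* if it occurs in one of these two sums. Compare $\Psi$ with $U\Theta'$ on the first kind of far pair, and with $\Theta V$ on the second. By (2) and (3),
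$$\mathbb E_\mu\sum_{(i,j)\text{ far}}|\Psi_{ij}|^2\le2\epsilon^2+2\theta^2K=4\epsilon^2.$$

Every other pair has $\sigma_i,\tau_j>0$ and $|\ln\sigma_i-\ln\tau_j|<\epsilon^2\lambda$. A uniformly random $v$ puts $\sigma_i$ and $\tau_j$ in different windows with probability at most $\epsilon^2$. Since $\mathbb E_\mu\|\Psi\|^2=1$, we can fix one $v$, the same for all inputs, for which these separated pairs have expected total weight at most $\epsilon^2$.

The map $\mathcal D(Z)=\sum_hL_hZR_h$ is an orthogonal projection on Hilbert–Schmidt space. It keeps exactly the entries whose two singular values lie in a common window. Hence $\mathbb E_\mu\|\Psi-\mathcal D\Psi\|^2\le5\epsilon^2$. Finally, $\widetilde\Psi=\mathcal D(U\Theta')$, so
$$\|\widetilde\Psi-\Psi\|^2=\|\mathcal D(U\Theta'-\Psi)\|^2+\|\Psi-\mathcal D\Psi\|^2.$$
The first term has expectation at most $\epsilon^2$ by (2). ∎

Fix this $v$, and let $\widetilde w(a,b|x,y)=\operatorname{tr}(M_x^a\widetilde\Psi_{xy}N_y^b\widetilde\Psi_{xy}^\dagger)$. By (1), Proposition 2 and Cauchy–Schwarz,
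$$\|\widetilde w-w\|_\mu\le3\epsilon(2+3\epsilon)\le7\epsilon,\qquad\|\widetilde w\|_\mu\le(1+3\epsilon)^2\le2.\tag{5}$$

The benefit of $\widetilde\Psi_{xy}$ is that the players can produce it from a state that does not depend on their inputs. In the next proposition, a *hit* is an outcome of a partial measurement other than failure.

**Proposition 3.** *For arbitrarily large $z$, there are a finite-dimensional shared state and local partial measurements with these properties:*

1. *Both players hit, with outputs $a,b$, with probability exactly $\widetilde w(a,b|x,y)/z$.*
2. *Alice hits with probability at most $\|U_x\|^2/z$.*
3. *Bob hits with probability at most $e^{2\lambda}\|V_y\|^2/z$.*

*Proof.* Let $\mathcal K$ be a finite nonempty set of indices that includes every window containing a singular value of some $U_x$ or $V_y$. Let $\mathcal M\subset\mathcal H$ be a finite-dimensional subspace containing the ranges of all the operators $\Theta'_yR_{y,h}$. Put
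$$Z=\sum_{h\in\mathcal K}|h\rangle\langle h|\otimes s_h\,\mathrm{Id}_{\mathcal M},\qquad z=\|Z\|^2.$$
Enlarging $\mathcal M$ makes $z$ as large as we like. The shared state is $Z/\sqrt z$.

Define $\mathsf A_x:\mathbb C^{\mathcal K}\otimes\mathcal M\to\mathcal H$ and $\mathsf B_y:\mathcal H\to\mathbb C^{\mathcal K}\otimes\mathcal M$ by
$$\mathsf A_x=\sum_h\langle h|\otimes s_h^{-1}L_{x,h}U_x,\qquad
\mathsf B_y=\sum_h|h\rangle\otimes\Theta'_yR_{y,h}.$$
Both are contractions, because
$$\mathsf A_x\mathsf A_x^\dagger\preceq\sum_hs_h^{-2}L_{x,h}U_xU_x^\dagger L_{x,h}\preceq\mathrm{Id},\qquad
\mathsf B_y^\dagger\mathsf B_y\preceq\sum_hR_{y,h}\preceq\mathrm{Id}.$$

Alice measures $(\mathsf A_x^\dagger M_x^a\mathsf A_x)_a$, and Bob measures the transposes of $(\mathsf B_yN_y^b\mathsf B_y^\dagger)_b$. The first property follows from $\mathsf A_xZ\mathsf B_y=\widetilde\Psi_{xy}$. The other two follow from
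$$\|\mathsf A_xZ\|^2\le\|U_x\|^2,\qquad
\|Z\mathsf B_y\|^2\le\sum_hs_h^2\operatorname{rank}R_{y,h}\le e^{2\lambda}\|V_y\|^2.\qquad∎$$

Call this experiment a *trial*. Let $G=e^{2\lambda}K/\epsilon$, take $z\ge G/\epsilon$, and set
$$T=\lfloor\epsilon z/G\rfloor,\qquad\nu=T/z,\qquad\eta=\epsilon\nu^2.$$
Then $\epsilon/(2G)\le\nu\le\epsilon/G$. The strategy is given in Figure 1.

> **Figure 1. The abortable strategy of Lemma 3.**
>
> 1. Alice aborts if $\|U_x\|^2>K/\epsilon$. Bob aborts if $\|V_y\|^2>K/\epsilon$.
> 2. They run $T$ independent trials. A player with no hit aborts.
> 3. Using shared randomness, they mark each trial independently with probability $\epsilon\nu$.
> 4. Each player looks at his or her first hit. If that trial is marked, the player outputs its outcome. Otherwise the player aborts.

Suppose $(x,y)$ passes Step 1. The probability $\pi$ that at least one player hits in a given trial is at most $2G/z$, so $T\pi\le2\epsilon$. The probability that the two first hits occur in the same trial, with outputs $a,b$, is
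$$\sum_{i=1}^T(1-\pi)^{i-1}\,\frac{\widetilde w(a,b|x,y)}z\ \in\ \big[(1-2\epsilon)\nu\widetilde w,\ \nu\widetilde w\big].$$
That trial is marked with probability $\epsilon\nu$. If the first hits occur in different trials, both are marked with probability $(\epsilon\nu)^2=\epsilon\eta$. Therefore
$$\sum_{a,b}|q/\eta-\widetilde w|\le2\epsilon\sum_{a,b}\widetilde w+\epsilon.$$
By (5), the inputs that pass Step 1 contribute at most $5\epsilon+7\epsilon$ to $\|q/\eta-w\|_\mu$.

By (3), the remaining inputs have probability at most $\epsilon$. On them $q=0$, so they contribute at most $\epsilon+\mathbb E_\mu|\sum_{a,b}w-1|$. As $13\epsilon=\delta$, this proves the error bound.

Finally $\eta\ge\epsilon^3/(4G^2)$, and so
$$\log(1/\eta)=O(\lambda+\kappa+\log(1/\epsilon))=O((\mathcal I+1)/\delta^4).$$
This completes the proof of Lemma 3. ∎

It remains to find a system of small information inside a protocol for many instances.

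**Proof of Theorem 3.** Put $n'=n-k$, and renumber so that the coordinates outside $S$ are $1,\dots,n'$. Write $X$ and $Y$ for the inputs on these coordinates.

Conditioning on $W$ gives the law of $(X,Y)$ relative entropy at most $\ln(1/\omega)$ from $\mu^{n'}$. By superadditivity and convexity, the law of a random coordinate has relative entropy at most $\ln(1/\omega)/n'$ from $\mu$. Pinsker's inequality then gives $\mathbb E_\mu|\sum_{a,b}w-1|\le\zeta$.

Apply Lemma 1. Let $\xi=(x_S,y_S)$ and $c=(m,a_S,b_S)$. The pair $(\xi,c)$ determines whether $W$ occurs, and $c$ takes
$$\Omega=2^{2C}(|\mathcal A||\mathcal B|)^k$$
values. For fixed $(\xi,c)$, let $E_X$ be the sum of Alice's effects over her outputs outside $S$. Let $E_X^{i,a}$ be the part of this sum in which her $i$-th output is $a$. Define $E'_Y$ and $E'^{\,i,b}_Y$ for Bob in the same way. All of these matrices lie between $0$ and the identity. The expectations below are under the unconditioned input distribution.

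We build a block-diagonal system with one block for each tuple $(i,\xi,c,x_{<i},y_{>i})$ of positive input probability such that $(\xi,c)\in W$. In this block, set
$$D=\left(\frac{\mu^k(\xi)\Pr[X_{<i}=x_{<i},\,Y_{>i}=y_{>i}]}{n'\omega}\right)^{1/2}D_0,$$
$$P_x^a=\mathbb E\big[E_X^{i,a}\mid X_{<i}=x_{<i},\,X_i=x,\,Y_{>i}=y_{>i}\big],$$
$$Q_y^b=\mathbb E\big[E'^{\,i,b}_Y\mid X_{<i}=x_{<i},\,Y_i=y,\,Y_{>i}=y_{>i}\big].$$
Given $(X_{\le i},Y_{\ge i})$, the variables $X_{>i}$ and $Y_{<i}$ are independent. Their laws depend only on $Y_{>i}$ and on $X_{<i}$, respectively. The weights of the system are therefore exactly the array $w$ in the statement.

To bound $\mathcal I_A$, fix $(\xi,c)$ and let
$$H_i=\mathbb E[E_X\mid X_{\le i},Y].$$
In the blocks with index $i$, we have $P_{X_i}=H_i$ and $\bar P_{Y_i}=H_{i-1}$. Both are functions of $(X_{\le i},Y_{\ge i})$. Also $Q_{Y_i}=\mathbb E[E'_Y\mid X_{\le i},Y_{\ge i}]$. We may thus replace $Q_{Y_i}$ by $E'_Y$ inside the expectation that defines $\mathcal I_A$.

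After this replacement, the sum over $i$ telescopes. Writing $\Sigma=D_0E'_YD_0^\dagger$,
$$\mathcal I_A=\frac1{n'\omega}\sum_{(\xi,c)\in W}\mu^k(\xi)\ \mathbb E\operatorname{tr}\!\big[(\varphi(H_{n'})-\varphi(H_0))\,\Sigma\big].$$

We have $\varphi(H_{n'})\preceq0$. The function $-\varphi$ is concave and vanishes at $0$, and $\operatorname{tr}\Sigma\le1$. Jensen's inequality in an eigenbasis of $H_0$ gives
$$\operatorname{tr}[-\varphi(H_0)\Sigma]\le-\varphi\big(\operatorname{tr}(H_0\Sigma)\big)=-\varphi\big(\Pr[c\mid\xi,Y]\big).$$
The quantity $\mathbf 1_W(\xi,c)\Pr[c\mid\xi,Y]$ has mean $\omega/\Omega$ when $c$ is uniform and $(\xi,Y)$ has its input distribution. A second application of Jensen's inequality yields
$$\mathcal I_A\le\frac{-\Omega\,\varphi(\omega/\Omega)}{n'\omega}=\frac{\ln(\Omega/\omega)}{n'}.$$

The same argument with the matrices $\mathbb E[E'_Y\mid Y_{\ge i},X]$, taken in decreasing order of $i$, gives the same bound on $\mathcal I_B$. Hence $\mathcal I\le2\ln(\Omega/\omega)/n'$, and Lemma 3 completes the proof. ∎

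**Remark 2.** Our non-abort probability is close to $\eta$ but need not equal it. We make no claim for the version of efficiency that requires exact equality on every input. Quantum inputs and more than two players are also not covered.

## References

- [ATYY17] A. Anshu, D. Touchette, P. Yao, N. Yu. Exponential separation of quantum communication and classical information. STOC 2017.
- [BBCR10] B. Barak, M. Braverman, X. Chen, A. Rao. How to compress interactive communication. STOC 2010.
- [BGKMT15] M. Braverman, A. Garg, Y. K. Ko, J. Mao, D. Touchette. Near-optimal bounds on bounded-round quantum communication complexity of disjointness. FOCS 2015.
- [Bra12] M. Braverman. Interactive information complexity. STOC 2012.
- [BW12] M. Braverman, O. Weinstein. A discrepancy lower bound for information complexity. RANDOM 2012.
- [DSV15] I. Dinur, D. Steurer, T. Vidick. A parallel repetition theorem for entangled projection games. Computational Complexity, 2015.
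- [Hol09] T. Holenstein. Parallel repetition: simplification and the no-signaling case. Theory of Computing, 2009.
- [JK21] R. Jain, S. Kundu. A direct product theorem for quantum communication complexity with applications to device-independent QKD. FOCS 2021.
- [JRS05] R. Jain, J. Radhakrishnan, P. Sen. Prior entanglement, message compression and privacy in quantum communication. CCC 2005.
- [KLLRX12] I. Kerenidis, S. Laplante, V. Lerays, J. Roland, D. Xiao. Lower bounds on information complexity via zero-communication protocols and applications. FOCS 2012.
- [LLR12] S. Laplante, V. Lerays, J. Roland. Classical and quantum partition bound and detector inefficiency. ICALP 2012.
- [Ope26] OpenAI. Exponential parallel repetition for two-player entangled games. In *Ten advances in mathematics and theoretical computer science*, 2026. Cited from memory; no result from it is used without proof.
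- [Raz98] R. Raz. A parallel repetition theorem. SIAM Journal on Computing, 1998.
- [She12] A. Sherstov. Strong direct product theorems for quantum communication and query complexity. SIAM Journal on Computing, 2012.
- [Tou15] D. Touchette. Quantum information complexity. STOC 2015.

## Appendix A. Proof of Claim 1

For $s\ge0$, direct integration gives
$$\varphi(s)=\int_0^\infty\left(e_t(s)-\frac s{1+t}\right)\frac{dt}t,\qquad s=\int_0^\infty\frac{s^2}{(s+t)^2}\,dt.$$

Let $\Delta=P-\bar P$ and $J=(\bar P+t)^{-1}$. Applying the resolvent identity twice,
$$(P+t)^{-1}=J-J\Delta J+J\Delta(P+t)^{-1}\Delta J.$$
Since $e_t(s)=s-t+t^2/(s+t)$ and $\mathbb E\Delta=0$, it follows that
$$\mathbb Ee_t(P)-e_t(\bar P)=\mathbb E\big[\rho_t\Delta(P+t)^{-1}\Delta\rho_t\big].$$
Integrating against $dt/t$ gives
$$\mathbb E\varphi(P)-\varphi(\bar P)=\int_0^\infty\mathbb E\big[\rho_t\Delta(P+t)^{-1}\Delta\rho_t\big]\frac{dt}t\ \succeq\ 0.\tag{6}$$

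Now write $e_t(P)=P(P+t)^{-1}P$, and substitute $P=\Delta+\bar P$ in the two outer factors. Using $(Z+Z')^\dagger(Z+Z')\preceq2Z^\dagger Z+2Z'^\dagger Z'$ and $(P+t)^{-1}\preceq t^{-1}\mathrm{Id}$, we obtain
$$\rho_te_t(P)\rho_t\preceq2\rho_t\Delta(P+t)^{-1}\Delta\rho_t+2t\,\bar P^2(\bar P+t)^{-2}.$$
Take expectations and integrate against $dt/t$. The first term is evaluated by (6), and the second integrates to $2\bar P$. ∎

## Appendix B. Proofs of the corollaries and of Remark 1

**Proof of Corollary 1.** Apply Theorem 1 with accuracy $\gamma=\delta/6$, and run $\lceil2\ln(1/\gamma)/\eta\rceil$ independent copies of the strategy. Alice sends one bit per copy, saying whether she aborted. Bob replies with the first copy in which neither aborted, and both use its outputs. If there is no such copy, they output arbitrarily.

Fix an input, and let $\Delta=\sum_{a,b}|q/\eta-p_\Pi|$. If $\Delta\le1/2$, then $s\ge\eta/2$, so a suitable copy exists with probability at least $1-\gamma$. Its outputs have law $q/s$, and
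$$\sum_{a,b}|q/s-p_\Pi|\le|1-s/\eta|+\Delta\le2\Delta.$$
If $\Delta>1/2$, the $\ell_1$ error is at most $2\le4\Delta$. In both cases the error is at most $4\Delta+2\gamma$. Its average under $\mu$ is at most $6\gamma=\delta$. ∎

**Proof of Corollary 2.** Apply Theorem 1 with accuracy $\delta/2$. Then $\mathbb E_\mu|s/\eta-1|\le\delta/2$ and $\mathbb E_\mu[e/\eta]\le\varepsilon+\delta/2$. Hence $\mathsf{eff}^*_{\varepsilon+\delta}(F,\mu)\le1/\eta$. ∎

**Proof of Remark 1.** Apply Theorem 1 with accuracy $\delta/2$ to every $\mu$. By letting Alice abort with additional probability, we may use one value of $\eta$ for all distributions.

The closure of the set of abortable strategies is compact and convex. The function $\|q/\eta-p_\Pi\|_\mu$ is continuous and convex in $q$, and linear in $\mu$. By the minimax theorem, some point of the closure has error at most $\delta/2$ on every input. An actual strategy close enough to that point has error at most $\delta$ on every input. The proof of Corollary 1 then applies to each input separately. ∎

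## Appendix C. Proof of Theorem 2

Let $k=\lfloor\delta^2n/(100\log(2|\mathcal A||\mathcal B|))\rfloor$. For $S\subseteq[n]$, let $W_S$ be the event that all instances in $S$ are solved. Starting from $S=\emptyset$, we add coordinates one at a time while maintaining $\Pr[W_S]\le(1-\varepsilon)^{|S|}$. We stop as soon as $\Pr[W_S]\le(1-\varepsilon)^k$, which proves the theorem.

Suppose we have not yet stopped. Then $|S|<k$ and $\omega=\Pr[W_S]>2^{-k}$. It suffices to find $i\notin S$ such that instance $i$ is failed with probability more than $\varepsilon$ given $W_S$.

Assume there is no such $i$, and apply Theorem 3 to $W_S$ with accuracy $\delta/4$. Since $n-|S|\ge n/2$,
$$\zeta\le\sqrt{4k\ln2/n}\le\delta/6.$$
By the choice of $k$, the resulting strategy has $\log(1/\eta)=O(\delta^{-4}(1+C/n))$.

The outputs that violate $F$ have total weight at most $\varepsilon$ under $\mu w$. Therefore
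$$\mathbb E_\mu\!\left[\left|\frac s\eta-1\right|+\frac e\eta\right]\le2\|q/\eta-w\|_\mu+\zeta+\varepsilon\le\frac\delta2+3\zeta+\varepsilon\le\varepsilon+\delta.$$
Thus $\log\mathsf{eff}^*_{\varepsilon+\delta}(F,\mu)=O(\delta^{-4}(1+C/n))$. For a sufficiently large absolute constant $c_0$, this contradicts the hypothesis. ∎
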